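# Estimation for second-order SPDEs with measurable coefficients in multiple space dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** One path of a linear parabolic SPDE on the unit cube of $\mathbb R^d$, $d\ge2$, is observed at $n$ times in $[0,1]$ and at $m$ grid points with spacing $h\asymp n^{-1/2}$. The conductivity matrix and the heat capacity are unknown measurable functions, on which only upper and lower bounds are assumed. We prove that the Green operator of the medium can be estimated at the rate $h$. A simple eigenvalue can be estimated at the parametric rate $(nm)^{-1/2}$ whenever the gradient of its eigenfunction lies in $L^4$. Both rates are attained up to logarithmic factors and cannot be improved. In the plane there is a phase transition: over all conductivities with $K^{-1}\le a\le K$, the minimax rate for the principal eigenvalue has the parametric exponent if and only if $K\le2$.

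**Keywords:** High-frequency data, Minimax rates, Multi-dimensional SPDEs, Numerical homogenization, Rough coefficients

**MSC Classification:** 62G05, 62M40, 60H15, 35B27

## 1 Introduction

Parabolic stochastic partial differential equations (SPDEs) describe quantities that diffuse under random forcing, such as temperatures, groundwater levels or concentrations. They have to be calibrated from finitely many sensors, and the medium between the sensors is rarely homogeneous. Rock, soil, tissue and composites vary on scales far below the sensor spacing.

Inference on the differential operator from discrete observations has concentrated on constant coefficients. In one space dimension, power variations were studied in [5], [9] and [10], and Hildebrandt and Trabs [12] determined how the attainable rate depends on the two mesh sizes. Tonaki, Kaino and Uchida [24, 25] treated two dimensions, and Bossert [6] treated an arbitrary dimension. Variable coefficients have been considered for other observation schemes and under structural assumptions: smooth diffusivities in [1] and [19], and diffusivities taking two values in [20] and [23].

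We ask what can be learned when nothing is known about the medium except upper and lower bounds. The coefficients themselves then cannot be estimated. We show that the macroscopic behaviour of the medium can.

- The Green operator, which gives the steady response to every source, has minimax rate $h$ up to logarithms (Theorem 1).
- Simple eigenvalues, which are the relaxation rates of the medium, can be estimated at the rate $(nm)^{-1/2}$ of the constant coefficient model, up to logarithms and a discrete $L^4$ norm of the gradient of the eigenfunction (Theorem 2). This holds in every dimension $d\ge2$.
- In the plane, the parametric rate holds uniformly over all media of contrast below $4$, and it fails for every larger contrast (Theorem 3).

To our knowledge these are the first convergence rates for a discretely observed SPDE whose leading coefficient has no smoothness, periodicity or other structure.

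The proofs use ideas from two other fields. Numerical homogenization shows that a rough elliptic operator has an almost local coarse version, see [16], [18] and [11]. Recovering such coarse models from deterministic measurements was explored numerically in [7]. From functional estimation we take bias reduction by Taylor expansion and sample splitting, in the form of Koltchinskii and Li [14]. Chaubet and Divol [8] use higher-order debiasing for eigenvalues of weighted Laplacians, given independent samples from a Hölder density.

Three further steps are needed here. We show that the coarse operator is a stable, local function of short-time covariances at the sensors. We remove the long-range spatial dependence caused by the coloured noise. Finally, we construct an iteration whose variance is controlled by the true eigenfunction alone. Notation for the proofs is collected at the start of Section 6.

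The model is the following equation on $D=(0,1)^d$, $d\ge2$, with Dirichlet boundary conditions:

$$
dX_t=-LX_t\,dt+L^{-\alpha/2}\,dW_t,\qquad X_0=\xi,\qquad L=-\rho^{-1}\operatorname{div}(a\nabla\,\cdot\,).\tag{1}
$$

The conductivity $a$ and the heat capacity $\rho$ are unknown, and $W$ is a cylindrical Brownian motion in $L^2(D,\rho\,dx)$. The damping parameter $\alpha\in(d/2-1,d/2)$ is assumed to be known. An unknown volatility $\sigma$ in front of the noise is absorbed by replacing $(a,\rho)$ with $\sigma^{-2}(a,\rho)$. In particular, the model of [6] without reaction term is the case $\rho(x)=\sigma^{-2}e^{\kappa\cdot x}$, $a=\eta\rho I$.

## 2 Probabilistic structure and statistical setup

Fix $K,K'>1$. Let $\Theta$ be the set of all measurable pairs $\theta=(a,\rho)$ with $a$ symmetric,

$$
K^{-1}I\le a(x)\le KI\qquad\text{and}\qquad 1/K'\le\rho(x)\le K'.
$$

The contrast of this class is $K^2$. The operator $L$ is the self-adjoint operator in $\mathcal H=L^2(D,\rho\,dx)$ associated with the form $\int a\nabla u\cdot\nabla u$ on $H_0^1(D)$. It has eigenvalues $0<\lambda_1<\lambda_2\le\dots$ and continuous orthonormal eigenfunctions $e_k$.

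The mild solution is $X_t=\sum_kx_k(t)e_k$, where $dx_k=-\lambda_kx_k\,dt+\lambda_k^{-\alpha/2}dW^k$. Put $\beta=1+\alpha>d/2$. By (7) below, the series converges in mean square at every point for $t>0$. The stationary solution has covariance

$$
\mathbb E[X_t(x)X_{t'}(y)]=\frac12\sum_k\lambda_k^{-\beta}e^{-\lambda_k|t-t'|}e_k(x)e_k(y).\tag{2}
$$

**Assumption 1 (Observation scheme).** Let $1/h\in\mathbb N$, $\mathbb G=h\mathbb Z^d\cap D$, $m=|\mathbb G|$ and $\tau=1/n$. We observe $X_{i\tau}(x)$ for $1\le i\le n$ and $x\in\mathbb G$, where $h\to0$ and $\tau\asymp h^2$.

Thus $nm\asymp h^{-d-2}$. This is the balanced design of [12]. If the sampling in time is finer, our upper bounds in terms of $h$ remain valid after thinning.

**Assumption 2 (Initial condition).** The initial value $\xi$ is independent of $W$, and $(\mathbb E\|\xi\|^p)^{1/p}\le C_0p$ for all $p\ge1$.

This covers deterministic initial values and the stationary solution. Lower bounds and minimax risks refer to the stationary solution.

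We write $\ell=\log(1/h)$ and $s_k=\tau\lambda_k$, and all statements are for sufficiently small $h$. Constants $c,C>0$ may change from line to line. They may depend on $d,\alpha,K,K'$, on the constants in the assumptions and on other parameters declared fixed, but not on $h$ or $\theta$.

For a bi-Lipschitz map $\Phi$ of $D$ onto itself, put

$$
\rho_\Phi=|\det\Phi'|,\qquad a_\Phi=\rho_\Phi\,(\Phi'^\top\Phi')^{-1}.\tag{3}
$$

The substitution $u\mapsto u\circ\Phi$ carries the energy and the norm of the medium $(I,1)$ to those of $(a_\Phi,\rho_\Phi)$. If $\Phi$ fixes the sensors, the two media therefore give the same law of the data. This is why the coefficients cannot be estimated uniformly over $\Theta$.

## 3 Estimation of the Green operator

Let $G_a=(-\operatorname{div}a\nabla)^{-1}$ be the Dirichlet Green operator on $L^2(D)$. Its operator norm distance metrizes $G$-convergence, the topology of homogenization theory [13].

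We base the estimator on fractionally differenced realized covariances. Their targets are the matrices

$$
P_j(x,y)=h^d\sum_kb(s_k)^2e^{-js_k}e_k(x)e_k(y),\qquad b(s)=e^{-s/2}\Big(\frac{1-e^{-s}}s\Big)^{\beta/2},\tag{4}
$$

for $j\ge0$ and $x,y\in\mathbb G$.

By a *block* we mean a time interval $[t_0,t_0+N\tau]\subset[0,1]$ with $t_0\in\tau\mathbb Z$ and $N\asymp n$. Write $(1-z)^\beta=\sum_{l\ge0}c_lz^l$. Fix $\chi\in C_c^\infty(-1/4,1/4)$ equal to one near zero, and a nonnegative, nonzero $w\in C_c^\infty(1/2,1)$. Let the weights $w_i$ be proportional to $w(i/N)$ with sum one. On a block we define

$$
\hat P_j(x,y)=2h^d\tau^{-\beta}\sum_iw_i\sum_{l\ge0}c_l\,\chi(l/N)\,X_{t_0+(i-j-1-l)\tau}(x)\,X_{t_0+i\tau}(y).\tag{5}
$$

Let $\mathbf P=\mathbf P(\theta)$ be the array of the $P_j(x,y)$ with $j\le j_0$ and $|x-y|\le R$. The cut-offs $j_0$ and $R/h$ are powers of $\ell$, chosen in Lemma 3. Let $\hat{\mathbf P}$ be the corresponding array (5), computed from the first half of the observation period.

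Choose a finite subset of $\Theta$ whose image is an $h$-net of $\mathbf P(\Theta)$ in the maximum norm. Let $\tilde\theta=(\tilde a,\tilde\rho)$ minimize $\|\hat{\mathbf P}-\mathbf P(\cdot)\|_\infty$ over this subset.

**Theorem 1.** *Under Assumptions 1 and 2, for every fixed $k$,*

$$
\sup_{\theta\in\Theta}\mathbb E_\theta\Big[\|G_{\tilde a}-G_a\|^2+|\lambda_k(\tilde\theta)-\lambda_k(\theta)|^2\Big]\le\ell^Ch^2 .
$$

*Conversely, every estimator $\hat G$ satisfies $\sup_{\theta\in\Theta}\mathbb E_\theta\|\hat G-G_a\|^2\ge ch^2$.*

The slow modes, which dominate $G_a$, are observed for only a bounded number of relaxation times. The estimator recovers them from the fast fluctuations at neighbouring sensors.

## 4 Eigenvalue estimation at the parametric rate

The bound for eigenvalues in Theorem 1 is far from optimal. Fix $k$ and $\mathfrak g>0$, and let $\Theta_{k,\mathfrak g}$ consist of those $\theta\in\Theta$ with $|\lambda_i-\lambda_k|\ge\mathfrak g$ for all $i\ne k$.

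For $k=1$ and small $\mathfrak g$ this is all of $\Theta$. Indeed, $\lambda_1$ is always simple, $\Theta$ is compact under $G$-convergence of $a$ and weak-$*$ convergence of $\rho$, and the eigenvalues are continuous for this convergence [13].

For a function on $\mathbb G$, extended by zero to the boundary, let $\nabla_hu$ be the vector of its difference quotients along the edges of the grid. Put $\|\nabla_hu\|_{p,h}^p=h^d\sum_{\text{edges}}|\nabla_hu|^p$.

**Theorem 2.** *Under Assumptions 1 and 2 there is an estimator $\hat\lambda$ such that, for all $\theta\in\Theta_{k,\mathfrak g}$,*

$$
\mathbb E_\theta(\hat\lambda-\lambda_k)^2\le\frac{\ell^C}{nm}\,\|\nabla_he_k\|_{4,h}^4 .
$$

*Conversely, for any $(a,\rho)\in\Theta$, every estimator of $\lambda_k$ has maximal mean squared error at least $c/(nm)$ on the one-parameter family $(e^ta,\rho)$, $0\le t\le(nm)^{-1/2}$.*

The estimator is constructed in Section 6.2. It adapts to the integrability of $\nabla e_k$.

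**Corollary 1.** *On $\Theta_{k,\mathfrak g}$, the root mean squared error of $\hat\lambda$ has the following bounds.*

1. *For $2\le p\le4$ it is at most $\ell^Ch^{1+d-2d/p}\|\nabla e_k\|_{L^p}^2$.*
2. *There is $K_d>1$, with $K_2=2$, such that for $K<K_d$ it is at most $\ell^C(nm)^{-1/2}$.*
3. *For every $K$ there is $\gamma>0$ such that it is at most $Ch^{d/2+\gamma}$.*

So for moderate contrast, complete ignorance of the medium costs only a logarithmic factor, compared with knowing it up to a single scalar. No restriction is placed on $K'$. We have not optimized the logarithms or the computational cost.

The union of the classes $\Theta$ is invariant under bi-Lipschitz changes of variables. Hence Theorem 2 also applies, with changed $K,K'$, to any bi-Lipschitz image of the cube with sensors at the images of the grid points. The estimator then uses only the labels of the sensors and a bound on the distortion.

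## 5 A phase transition in two space dimensions

The $L^4$ norm in Theorem 2 reflects a real obstruction. Let $d=2$, so that $\alpha\in(0,1)$ and the parametric rate is $h^2$. Put

$$
\mathfrak R_h(K)=\inf_{\hat\lambda}\sup_{\theta\in\Theta}\big(\mathbb E_\theta(\hat\lambda-\lambda_1)^2\big)^{1/2}.
$$

**Theorem 3.** *Let $d=2$ and let Assumption 1 hold. If $K<2$, then $ch^2\le\mathfrak R_h(K)\le\ell^Ch^2$. If $K\ge2$, then*

$$
h^{\,2-\frac{K-2}{K-1}\left(1-\max(\alpha,1/K)\right)+o(1)}\le\mathfrak R_h(K)\le h^{\,1+2/K-o(1)} .
$$

*In particular, $\mathfrak R_h(K)=h^{2+o(1)}$ if and only if $K\le2$. For $K\ge2$ and $\alpha\le1/K$ we have $\mathfrak R_h(K)=h^{1+2/K+o(1)}$.*

The threshold is the value of $K$ at which Astala's integrability exponent $2K/(K-1)$ from [3] equals $4$. It is located exactly for every $\alpha$. When $K>2$ and $\alpha>1/K$ the two exponents differ, and we do not determine the exact one.

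## 6 Proofs

We write $\|\cdot\|$ for the norm of $\mathcal H$, for Euclidean norms and for operator norms. For vectors, matrices and arrays, $\|\cdot\|_p$ is the entrywise $p$-norm and $\langle\cdot,\cdot\rangle$ is the entrywise scalar product.

For a random or deterministic $Z$, the notation $Z\prec\varepsilon$ means that $(\mathbb E|Z|^p)^{1/p}\le(p\ell)^C\varepsilon$ for all $p\ge1$. This relation is stable under sums, products and maxima over $h^{-C}$ variables. An error is *negligible* if, for any prescribed $q$, it can be made $O(h^q)$ by enlarging the logarithmic cut-offs.

Put

$$
\Pi u=h^{d/2}u|_{\mathbb G},\qquad T=e^{-\tau L},\qquad B=\Pi\,b(\tau L).
$$

We read $\Pi f(L)\Pi^*$ as $\sum_kf(\lambda_k)\Pi e_k(\Pi e_k)^\top$, so that $P_j=BT^jB^*$. For $f\in\mathbb R^{\mathbb G}$, let $\mathcal Jf$ be the function that is equal on each grid cell to $h^{-d/2}f$ at the lower corner of the cell. Put $\mathsf Df=(\nabla_hf,f)$ and $|f|=\|\mathsf Df\|$. The discrete Poincaré inequality gives $\|f\|_p\le C\|\nabla_hf\|_p$.

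We extend the medium to $\mathbb R^d$ by reflections in the faces of the cube, and we extend functions oddly. Then $e^{-tL}u(x)=\int_{\mathbb R^d}\bar p_t(x,y)u(y)\rho(y)\,dy$, where $\bar p$ is the heat kernel of the extended medium. We use two classical facts. First, by [2, 21], $\int\bar p_t(x,y)\rho(y)\,dy=1$ and

$$
ct^{-d/2}e^{-C|x-y|^2/t}\le\bar p_t(x,y)\le Ct^{-d/2}e^{-c|x-y|^2/t}.\tag{6}
$$

The Dirichlet kernel satisfies $0\le p_t\le\bar p_t$. Taking $t=\tau/s$ gives

$$
h^d\sum_{s_k\le s}e_k(x)^2\le Cs^{d/2}\qquad(s>0,\ x\in D).\tag{7}
$$

Second, $\cos(t\sqrt L)$ enlarges supports by at most $C|t|$, and the same holds in the extended medium [22].

### 6.1 Proofs of Section 3

#### 6.1.1 The coarse operator

**Lemma 1.** *For all $t>0$ we have $\|\Pi e^{-tL}\Pi^*\|\le C(1+h^dt^{-d/2})$, and for $t\asymp h^2$ we have $\Pi e^{-tL}\Pi^*\ge cI$. In particular, $cI\le BB^*\le CI$. For $t\asymp h^2$ and $2\le p\le4$,*

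$$
h^d\sum_Q\big(\operatorname{osc}_Qe^{-tL}u\big)^p\le C\min\big(\|u\|_{L^p}^p,\ h^p\|\nabla u\|_{L^p}^p\big),\tag{8}
$$

*where $Q$ runs over the closed grid cells and the second bound is for $u\in H^1_0(D)$. Finally,*

$$
\|\mathcal JBu-u\|+h|Bu|\le C\|(1-T)^{1/2}u\|\qquad(u\in\mathcal H).\tag{9}
$$

*Proof.* The entry $(x,y)$ of $\Pi e^{-tL}\Pi^*$ is $h^d\sum\pm\bar p_t(x,y')$, summed over the reflections $y'\in h\mathbb Z^d$ of $y$. Summing (6) along a row gives the upper bound. For $t=\varepsilon h^2$ with a small constant $\varepsilon$, (6) makes the matrix diagonally dominant, and hence at least $cI$.

For a unit vector $f$, the function $t\mapsto\langle f,\Pi e^{-tL}\Pi^*f\rangle$ is decreasing and log-convex. It is at most $C$ at $\varepsilon h^2/2$ and at least $c$ at $\varepsilon h^2$, so it is bounded below for $t\asymp h^2$. The bounds on $BB^*$ follow from $e^{-(1+\beta)s}\le b(s)^2\le e^{-s}$.

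Let $u_Q$ be the mean of $u$ on $Q$. For $x\in Q$, Jensen's inequality and (6) give

$$
|e^{-tL}u(x)-u_Q|^p\le Ch^{-2d}\int_Q\int_{\mathbb R^d}e^{-c|y|^2/h^2}|u(z+y)-u(z)|^p\,dy\,dz .
$$

Sum over $Q$ and use $\|u(\cdot+y)-u\|_{L^p(D)}\le C\min(\|u\|_{L^p},|y|\|\nabla u\|_{L^p})$. This gives (8).

For (9), write $b(\tau L)u=T^{1/2}u'$. The eigenfunction coefficients of $u'$ are no larger in modulus than those of $u$. Apply (8) with $p=2$, using the gradient bound for the part of $u'$ with $s_k\le1$ and the other bound for the rest. This bounds $\|\mathcal JBu-b(\tau L)u\|+h\|\nabla_hBu\|$ by the right side of (9). It remains to note that $0\le1-b(s)\le C(1-e^{-s})$. ∎

Consider operators between spaces of functions on $D$, on $\mathbb G$ or on the edges. We call such an operator *banded* if it enlarges supports by at most $\ell^Ch$. We call it *local* if its norm is at most $\ell^C$ and it is banded up to a negligible error in norm. Sums, products and adjoints of local operators are local, and so are powers of order at most $\ell^C$ of a local contraction. By the Neumann series, the inverse of a self-adjoint local operator $V\ge\ell^{-C}$ is local.

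Let $\varphi$ be even, holomorphic and rapidly decreasing on the strip $|\operatorname{Im}z|\le1$. Then

$$
\varphi(\sqrt{\tau L})=\frac1{2\pi}\int\hat\varphi(t)\cos(t\sqrt{\tau L})\,dt,\qquad|\hat\varphi(t)|\le Ce^{-|t|}.
$$

By finite propagation this operator is local. Moreover, it maps the function $1$ to the constant $\varphi(0)$, up to a negligible error, outside a boundary layer of width $\ell^Ch$.

This applies to $e^{-z^2}$. It also applies to $e^{z^2/4}b(z^2)$, because $(1-e^{-z^2})/z^2$ has no zeros in the strip. The operator $\Pi T^{1/4}$ is handled directly by (6). Hence $T$ and $B$ are local, and $(1-T)1$ and $B1-h^{d/2}\mathbf 1$ are negligible outside such a layer.

**Lemma 2.** *Let $r\in\{1,d\}$ and $M_z=(1-zT)^r$. On a fixed complex neighbourhood of $[0,1]$ there are uniformly bounded holomorphic families $U_r(z):\mathbb C^{\mathbb G}\to\mathcal H$ and $S_r(z):\mathbb C^{\mathbb G}\to\mathbb C^{\mathbb G}$ with the following properties. For real $z$ they are local, and*

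$$
BU_r=I,\qquad M_zU_r=B^*S_r,\qquad S_r=U_r^*M_zU_r,\qquad\langle Bu,S_rBu\rangle\le\langle u,M_zu\rangle .\tag{10}
$$

*If $M_zu=0$, then $U_r(z)Bu=u$ and $S_r(z)Bu=0$. For $z\in[0,1]$,*

$$
S_r(z)^{-1}=BM_z^{-1}B^*=\sum_{j\ge0}\binom{j+r-1}{j}z^jP_j .\tag{11}
$$

*Proof.* Let $B^+=B^*(BB^*)^{-1}$, and let $\mathsf Q=1-B^+B$ be the orthogonal projection onto $\ker B$. For a unit vector $u\in\ker B$ and $z\in[0,1]$, Jensen's inequality and (9) give

$$
\langle u,M_zu\rangle\ge\langle u,(1-T)u\rangle^r\ge c .
$$

Thus $\mathsf QM_z\mathsf Q+1-\mathsf Q$ has a bounded inverse on a fixed neighbourhood of $[0,1]$, and it is positive there for real $z$. Define the Schur complement $S_r$ by

$$
U_r=B^+-(\mathsf QM_z\mathsf Q+1-\mathsf Q)^{-1}\mathsf QM_zB^+,\qquad S_r=(B^+)^*M_zU_r .
$$

These formulas give boundedness, holomorphy and locality.

The vector $u=U_rf$ is the unique solution of $Bu=f$, $\mathsf QM_zu=0$. This yields the three identities in (10), the assertion on the kernel of $M_z$, and (11). For the inequality, write $u=U_rBu+u_0$ with $u_0\in\ker B$. Then $\langle u,M_zu\rangle=\langle Bu,S_rBu\rangle+\langle u_0,M_zu_0\rangle$, and the last term is nonnegative. ∎

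For $0\le\mu\le1+\sup_\Theta\lambda_k$ put

$$
\mathcal S(\mu)=\tau^{-1}S_1(e^{\tau\mu}).
$$

This is an exact coarse version of $L-\mu$, since $\mathcal S(\lambda_k)Be_k=0$. By holomorphy, $\|\mathcal S(\mu)-\mathcal S(\mu')\|\le C|\mu-\mu'|$.

We call a map $\Psi$ from arrays to banded matrices *regular* if it has two properties:

- it is real on real arrays, and its entries are holomorphic and bounded by $\ell^C$ on a complex $\ell^{-C}$-neighbourhood of $\mathbf P(\Theta)$ in the maximum norm;
- each entry depends only on coordinates located within distance $\ell^Ch$ of it.

By Cauchy's estimates, the derivatives of any fixed order are then bounded by $\ell^C$ on a smaller neighbourhood of the same kind.

**Lemma 3.** *The cut-offs $j_0$ and $R$ can be chosen so that $|P_j(x,y)|\le h^d$ for $j\le j_0$ and $|x-y|>R$, and so that the following holds. There are maps $S^\circ$ and $\mathsf A_\mu$, regular uniformly in $\mu$, such that for all $\theta\in\Theta$*

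$$
\|S_d(1)-S^\circ(\mathbf P)\|\le h^d,\qquad\|\mathcal S(\mu)-\mathsf D^\top\mathsf A_\mu(\mathbf P)\mathsf D\|\le h^d .
$$

*Proof.* The series (11) converges too slowly at $z=1$, so we extrapolate. Let $z_i$ be the Chebyshev nodes of degree $\nu=\lceil C\ell\rceil$ in $[0,1-\ell^{-2}]$, with Lagrange polynomials $\omega_i$.

A polynomial of degree $\nu$ that is bounded by one on this interval is bounded by a constant on $[0,1+\ell^{-2}]$. On the larger interval we therefore have $\sum_i|\omega_i|\le C\ell$, and $|\omega_i'|\le\ell^C$ by Markov's inequality. By Bernstein's theorem, $S_r$ is within $Ce^{-c\nu}$ of a polynomial of degree $\nu$ there. Hence $S_r(z)-\sum_i\omega_i(z)S_r(z_i)$ is negligible on $[0,1+\ell^{-2}]$.

At the nodes, $cI\le S_r(z_i)^{-1}\le C\ell^{2r}I$. Truncate (11) at $j_0=\lceil\ell^C\rceil$, and then, using locality, truncate the $P_j$ at a distance $R=\ell^Ch$. This gives a linear function $V_i(\mathbf P)$ that approximates $S_r(z_i)^{-1}$ with negligible error.

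With $\varepsilon=c\ell^{-2r}$, the polynomial $\varepsilon\sum_{j\le\ell^C}(I-\varepsilon V_i)^j$ approximates $S_r(z_i)$ with negligible error. It is regular, because $\|I-\varepsilon V_i\|\le1$ on an $\ell^{-C}$-neighbourhood of $\mathbf P(\Theta)$. Summing with the weights $\omega_i(z)$ gives regular approximations $S_r^\circ(z)$ of $S_r(z)$. We take $S^\circ=S_d^\circ(1)$. By the bound on $\omega_i'$, the map

$$
\mathsf A''_\mu=\tau^{-1}\big(S_1^\circ(e^{\tau\mu})-S_1^\circ(1)\big)
$$

is also regular.

It remains to write $S=S_1(1)$ in divergence form. By symmetry,

$$
\langle f,Sf'\rangle=-\frac12\sum_{x,y}S(x,y)\big(f(x)-f(y)\big)\big(f'(x)-f'(y)\big)+\sum_x(S\mathbf 1)(x)f(x)f'(x).
$$

From (10) we get $SB1=U_1(1)^*(1-T)1$. By locality, $S\mathbf 1$ is therefore negligible outside a boundary layer of width $\ell^Ch$. Drop those terms, and replace $S$ by $S_1^\circ(1)$ in the others.

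Each remaining difference $f(x)-f(y)$ is $h$ times a signed sum of values of $\nabla_hf$ along a fixed path of at most $\ell^C$ edges. The same holds for each $f(x)$ in the layer, using a path to the boundary. Since $h^2\asymp\tau$, we obtain a regular map $\mathsf A'$ with $\tau^{-1}S=\nabla_h^\top\mathsf A'(\mathbf P)\nabla_h$ up to a negligible error. Take $\mathsf A_\mu=\operatorname{diag}(\mathsf A',\mathsf A''_\mu)$. ∎

#### 6.1.2 Realized covariances

For the stationary solution $Y$, the sequence $\tau^{-\beta/2}\Pi Y_{i\tau}$ has by (2) the spectral density $\mathsf f(\omega)=\Pi g_\omega(\tau L)\Pi^*$, where

$$
g_\omega(s)=\frac12s^{-\beta}\frac{\sinh s}{\cosh s-\cos\omega},\qquad|\omega|\le\pi .\tag{12}
$$

Put $\varsigma(s)=\min(s^{-d/2},s^{-\beta})$ and $\Sigma=\Pi\varsigma(\tau L)\Pi^*$. Summing (7) dyadically gives $\|\Sigma\|_\infty\le C\ell$.

We say that a random variable *belongs to* a block if it is a function of the increments of $W$ in that block and of independent auxiliary variables reserved for it. Variables that belong to non-overlapping blocks are independent, and each is independent of the past before its block.

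**Lemma 4.** *Consider a block with $\|X_{t_0}\|\prec1$. Uniformly in $j\le j_0$, we have $\hat P_j=P_j+\mathcal N_j+\mathcal R_j$, where $\mathcal N_j$ is centred and belongs to the block, $\|\mathcal N_j\|_\infty\prec h$ and $\|\mathcal R_j\|_\infty\prec h^d$. For every matrix $\Xi$,*

$$
\operatorname{Var}\langle\Xi,\mathcal N_j\rangle\le Ch^2\operatorname{tr}(\Xi^\top\Sigma\,\Xi\,\Sigma).\tag{13}
$$

*Proof.* Put $\langle\omega\rangle=|\omega|+1/N$. For $\phi\in C_c^\infty(\mathbb R)$, Fourier inversion gives

$$
\Big|\sum_lc_l\phi(l/N)e^{\mathrm il\omega}\Big|=\frac1{2\pi}\Big|\int\hat\phi(y)\big(1-e^{\mathrm i(\omega+y/N)}\big)^\beta dy\Big|\le C_\phi\langle\omega\rangle^\beta .\tag{14}
$$

The constant $C_\phi$ is controlled by the support and finitely many derivatives of $\phi$.

Let $Y$ be the stationary solution driven by $W$ after time $t_0$, with an independent auxiliary value $Y_{t_0}$. Let $\mathcal N_j$ be the statistic (5) computed from $Y$, minus its mean. Without the factor $\chi$, this mean would equal $P_j$, by (2). Since $\sum_{l\ge cN}|c_l|\le CN^{-\beta}$, the factor changes it by $O(h^d)$.

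For $t-t_0\ge c$, the difference $X_t-Y_t=e^{-(t-t_0)L}(X_{t_0}-Y_{t_0})$ and its time derivatives are $\prec1$, uniformly in space. Expand (5) with $X=Y+(X-Y)$.

- If $X-Y$ is the first factor, sum over $l$ for fixed $i$, and use (14) at $\omega=0$.
- If it is the second factor, sum over $l$ for fixed $i-l$, and include $w$ in $\phi$.

In both cases the contribution is $\prec h^d\tau^{-\beta}N^{-\beta}\asymp h^d$. This proves the bound on $\mathcal R_j$.

The variance of a Gaussian quadratic form is at most twice the second moment of its decoupled version. By (14), and by the smoothness of $w$, we get for any fixed $q$

$$
\operatorname{Var}\langle\Xi,\mathcal N_j\rangle\le C\iint\langle\omega\rangle^{2\beta}(1+N|\omega-\omega'|)^{-q}\operatorname{tr}\big(\Xi^\top\mathsf f(\omega)\,\Xi\,\mathsf f(\omega')\big)\,d\omega\,d\omega',
$$

with distances taken on the circle. We have $\langle\omega\rangle\le\langle\omega'\rangle(1+N|\omega-\omega'|)$. For $c/N\le s\le1$,

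$$
\langle\omega\rangle^\beta g_\omega(s)\le Cs^{-\alpha}(s+|\omega|)^{\alpha-1}\le Cs^{-\max(\alpha,1)}\le Cs^{-d/2},
$$

and for $s\ge1$ the left side is at most $Cs^{-\beta}$. So $\langle\omega\rangle^\beta\mathsf f(\omega)\le C\Sigma$, and (13) follows from $1/N\asymp h^2$. In particular, each entry of $\mathcal N_j$ has variance at most $C\ell^2h^2$. Gaussian hypercontractivity then gives $\|\mathcal N_j\|_\infty\prec h$. ∎

#### 6.1.3 Proof of Theorem 1

*Upper bounds.* A tilde marks the objects of the medium $\tilde\theta$. Put $\varepsilon=\|\tilde{\mathbf P}-\mathbf P\|_\infty+h$. By Lemma 4, $\varepsilon\le2\|\hat{\mathbf P}-\mathbf P\|_\infty+2h\prec h$. Regular maps are $\ell^C$-Lipschitz on $\mathbf P(\Theta)$, so Lemma 3 gives

$$
|\langle f,(\tilde{\mathcal S}(\mu)-\mathcal S(\mu))f'\rangle|\le\ell^C\varepsilon\,|f|\,|f'| .\tag{15}
$$

Let $L_\tau=\tau^{-1}(1-T)$. Regard $V=L^{-1/2}$ and $V_h=\mathcal JBL_\tau^{-1/2}$ as operators from $\mathcal H$ to $L^2(D)$. Then $VV^*=G_a$, and $V_hV_h^*=\mathcal J\mathcal S(0)^{-1}\mathcal J^*$ by (11). From (9) and $0\le L_\tau^{-1}-L^{-1}\le\tau$ we get $\|V-V_h\|\le Ch$ and $|\mathcal S(0)^{-1}f|\le C\|f\|$.

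The same holds for $\tilde\theta$, and $\mathcal J$ does not depend on the medium. Hence, by (15),

$$
\|G_{\tilde a}-G_a\|\le Ch+\big\|\mathcal S(0)^{-1}\big(\tilde{\mathcal S}(0)-\mathcal S(0)\big)\tilde{\mathcal S}(0)^{-1}\big\|\le\ell^C\varepsilon .
$$

Next let $u\in\operatorname{span}(e_1,\dots,e_k)$ and $\lambda_k\le\mu\le\lambda_k+1$. By (9), $|Bu|\le C\|u\|$. Thus (10) and (15) give

$$
\langle Bu,\tilde{\mathcal S}(\mu)Bu\rangle\le(\lambda_k-\mu+\ell^C\varepsilon)\|u\|^2 .
$$

If the bracket is negative, then by (10) the operator $1-e^{\tau\mu}\tilde T$ is negative definite on a $k$-dimensional space, so $\tilde\lambda_k<\mu$. Exchanging the two media gives

$$
|\tilde\lambda_k-\lambda_k|\le\ell^C\varepsilon .\tag{16}
$$

If $\ell^C\varepsilon\ge1$, this bound is trivial because $\lambda_k$ is bounded on $\Theta$.

*Lower bound.* Let $\Phi(x)=x+c_1h\sin(2\pi x_1/h)(1,0,\dots,0)$. For a small constant $c_1$, the medium (3) lies in $\Theta$ and gives the same law of the data as $(I,1)$.

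Fix a nonzero $u\in C_c^\infty(D)$ and put $f=-\rho_\Phi\,(\Delta u)\circ\Phi$. Then $\|f\|\le C$ and $G_{a_\Phi}f=u\circ\Phi$. Let $\zeta=\sin(2\pi x_1/h)\,\partial_1u$. Taylor's formula gives $\int(u\circ\Phi-u)\zeta\ge ch$. Since $u-G_If$ is bounded in $H^2_{\rm loc}$, two integrations by parts give $\int(u-G_If)\zeta=O(h^2)$. Therefore $\|G_{a_\Phi}-G_I\|\ge ch$, which proves the claim. ∎

### 6.2 Proofs of Section 4

We now choose the net defining $\tilde\theta$ within $\Theta_{k,\mathfrak g}$, as an $h$-net for that class. Let $t_*$ be the end of the block used for $\tilde\theta$. Outside an event of probability at most $h^{2d}$, we have

$$
\|\tilde{\mathbf P}-\mathbf P\|_\infty\le\ell^Ch\qquad\text{and}\qquad\|X_{t_*}\|\le\ell^C .\tag{17}
$$

Until the end of the proof of the upper bound, we condition on the past up to $t_*$ and assume (17). So $\tilde\theta$ is deterministic, and Lemma 4 applies to all later blocks. The total number of blocks used below depends only on $d$.

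#### 6.2.1 Removing bias and long-range dependence

Consider an estimator $\hat Z$ of $\mathbf P$ or of a banded matrix, computed on a block, and call its target $Z$. We say that $\hat Z$ has *type* $\varkappa$ if $\hat Z=Z+\mathcal N+\mathcal R$, where all terms are supported in a common band, $\mathcal N$ is centred and belongs to the block, and

$$
\|\mathcal N\|_\infty\prec h,\qquad\|\mathcal R\|_\infty\prec h^d,\qquad\operatorname{Var}\langle\Xi,\mathcal N\rangle\prec\varkappa\|\Xi\|_2^2\quad\text{for all }\Xi .
$$

Type $h^2$ is what uncorrelated entries would give. Lemma 4 and the Cauchy–Schwarz inequality provide only type $h^{2-d}$.

**Lemma 5.** *Suppose that $\mathbf P$ has an estimator of type $\varkappa$ on every block. Then so does $\Psi(\mathbf P)$, for every regular map $\Psi$.*

*Proof.* Split the block into $d-1$ blocks, with estimators $\hat{\mathbf P}^{(i)}=\mathbf P+\mathcal N^{(i)}+\mathcal R^{(i)}$. As in [14], put

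$$
\hat\Psi=\sum_{i=0}^{d-1}\frac1{i!}\Psi^{(i)}(\tilde{\mathbf P})\big[\hat{\mathbf P}^{(1)}-\tilde{\mathbf P},\dots,\hat{\mathbf P}^{(i)}-\tilde{\mathbf P}\big].
$$

Omitting the $\mathcal R^{(i)}$ changes the entries by $\prec h^d$. By independence, the mean of the resulting expression is the Taylor polynomial of degree $d-1$ evaluated at $\mathbf P$. By (17), it differs from $\Psi(\mathbf P)$ by $\prec h^d$. Let $\mathcal N$ be this expression minus its mean. Then $\|\mathcal N\|_\infty\prec h$.

Given the other noises, $\mathcal N$ is an affine function of $\mathcal N^{(i)}$. Its linear part has at most $\ell^C$ nonzero entries in each row and column, all of size $\prec1$, so its norm is $\prec1$. The Efron–Stein inequality now gives the variance bound. ∎

**Lemma 6.** *On every block, $\mathbf P$ has an estimator of type $h^2$.*

*Proof.* The entries of $\hat P_j$ outside the band have almost zero mean, and we use them as control variates. We first construct a regular map $F$ with

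$$
F(\cdot)(x,z)=\mathbb 1_{\{x=z\}}\ \text{ for }|x-z|\le2R,\qquad\|F(\mathbf P)\,\Sigma\,F(\mathbf P)^\top\|\le\ell^C .\tag{18}
$$

The part of $\Sigma$ with $s_k\le1$ is at most $CB(1-T)^{-d}B^*$. By Lemma 1, the remaining part has norm at most $C\sum_{i\ge0}2^{i(d/2-\beta)}\le C$. Hence $\Sigma\le CS_d(1)^{-1}$. Since $\|\Sigma\|\le C\ell h^{-d}$, Lemma 3 gives $\|S^\circ(\mathbf P)\Sigma^{1/2}\|\le C$.

Let $\mathbb G_x=\{z\in\mathbb G:|z-x|\le2R\}$. Take a unit vector $f$ supported in $\mathbb G_x$, and put $u=U_d(1)f$. Then $\|u\|\le C$, and (9) gives

$$
\|(1-T)^{1/2}u\|\ge ch\|\nabla_hf\|\ge ch/R .
$$

By Jensen's inequality, $\langle f,S_d(1)f\rangle=\langle u,(1-T)^du\rangle\ge\ell^{-C}$. So the submatrix $S^\circ[\mathbb G_x,\mathbb G_x]$ has an inverse of norm at most $\ell^C$ on an $\ell^{-C}$-neighbourhood of $\mathbf P(\Theta)$.

Define row $x$ of $F$ as row $x$ of $S^\circ[\mathbb G_x,\mathbb G_x]^{-1}S^\circ[\mathbb G_x,\mathbb G]$. This map is regular and has the first property in (18). It has the second because $F=VS^\circ$ with a banded matrix $V$ of norm at most $\ell^C$.

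Now suppose that type $\varkappa$ is available for $\mathbf P$. On the first half of a block, Lemma 5 gives an estimator $\hat F=F(\mathbf P)+\mathcal N'+\mathcal R'$ of type $\varkappa$. It inherits the first property in (18). On the second half, compute the full matrices $\hat P_j$. The new estimator is

$$
(\hat F\hat P_j)(x,y),\qquad j\le j_0,\quad|x-y|\le R .
$$

For these indices, $(\hat FP_j)(x,y)-P_j(x,y)$ involves only entries $P_j(z,y)$ with $|z-y|>R$, so it is $\prec h^d$. Up to a remainder $\prec h^d$, the error is therefore $(F(\mathbf P)+\mathcal N')\mathcal N_j$. This is centred and has entries $\prec h$.

Let $\Xi$ be supported in $|x-y|\le R$. By (13), (18) and $\|\Sigma\|_\infty\le C\ell$,

$$
\operatorname{Var}\langle\Xi,F(\mathbf P)\mathcal N_j\rangle\prec h^2\operatorname{tr}(\Xi\Sigma\Xi^\top)\prec h^2\|\Xi\|_2^2 ,
$$

because each row of $\Xi$ has at most $\ell^C$ nonzero entries.

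Next, $\langle\Xi,\mathcal N'\mathcal N_j\rangle=\langle\Xi\mathcal N_j^\top,\mathcal N'\rangle$. The restriction of $\Xi\mathcal N_j^\top$ to the band of $\mathcal N'$ has $2$-norm $\prec h\|\Xi\|_2$. Conditioning on $\mathcal N_j$ shows that this term has variance $\prec\varkappa h^2\|\Xi\|_2^2$.

Summing over $j\le j_0$ costs a factor $\ell^C$. So the new estimator has type $h^2+h^2\varkappa$. Starting from $h^{2-d}$, we reach type $h^2$ after $\lceil d/2\rceil$ repetitions. ∎

#### 6.2.2 Proof of Theorem 2

Write $\lambda=\lambda_k$, $e=e_k$ and $v=Be$, and similarly with tildes. By (9), $c\le\|v\|\le|v|\le C$. By (16) and (17), $\lambda$ lies in a known interval $\mathcal M=[\tilde\lambda-\ell^Ch,\tilde\lambda+\ell^Ch]$.

*Step 1: a preconditioner.* Put $\tilde U=\tilde U_1(e^{\tau\tilde\lambda})$ and $\tilde w=\tilde U^*\tilde e$. Lemma 2 gives $\tilde U\tilde v=\tilde e$, so $\langle\tilde w,\tilde v\rangle=1$. Thus $\mathsf P=I-\tilde v\tilde w^\top$ is a projection onto $\tilde w^\perp$.

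Let $\tilde M^\dagger$ be the inverse of $\tau^{-1}(1-e^{\tau\tilde\lambda}\tilde T)$ on $\tilde e^\perp$, extended by zero, and put $\mathsf R=\mathsf P\tilde B\tilde M^\dagger\tilde B^*$. The gap condition gives $\|\tilde L_\tau\tilde M^\dagger\|\le C$. From (9) and (10) we obtain

$$
\|\mathsf D\mathsf R\mathsf D^\top\|\le C,\qquad\mathsf R\tilde{\mathcal S}(\tilde\lambda)=\mathsf P\tilde B(1-\tilde e\otimes\tilde e)\tilde U=\mathsf P .
$$

Together with (15), this gives

$$
|\mathsf R(\tilde{\mathcal S}(\tilde\lambda)-\mathcal S(\mu))f|\prec h|f|\qquad(\mu\in\mathcal M).\tag{19}
$$

Since $\mathcal S(\lambda)v=0$, it follows that $v=c_*\tilde v+\mathsf Pv$, where $c_*=\langle\tilde w,v\rangle$ and $|\mathsf Pv|\prec h$. By Lemma 2,

$$
\langle v,\mathcal S(\mu)v\rangle=\tau^{-1}\big(1-e^{\tau(\mu-\lambda)}\big)\langle e,U_1(e^{\tau\mu})v\rangle=(\lambda-\mu)(1+O(\tau)).\tag{20}
$$

Apply (20) at $\mu=0$ to both media and compare them using (15). This gives $|\lambda-c_*^2\tilde\lambda|\prec h$, and hence $|c_*^2-1|\prec h$. Put $\bar v=v/c_*$ and $\Upsilon=\|\mathsf D\bar v\|_4$. Then

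$$
ch^{d/4}\le\Upsilon\le C,\qquad\Upsilon^4\le Ch^d\|\nabla_he\|_{4,h}^4 .\tag{21}
$$

*Step 2: the estimator.* One *round* turns a value $\mu\in\mathcal M$ into a new value, using $2d+1$ fresh blocks. On each block, Lemmas 5 and 6 give an estimator $\hat{\mathsf A}_i$ of $\mathsf A_\mu(\mathbf P)$ of type $h^2$. Put $\hat{\mathcal S}_i=\mathsf D^\top\hat{\mathsf A}_i\mathsf D$ and

$$
u_0=\tilde v,\qquad u_i=u_{i-1}-\mathsf R\hat{\mathcal S}_iu_{i-1}\quad(1\le i\le d).
$$

Compute $u_d'$ in the same way from the next $d$ blocks. The new value is the projection onto $\mathcal M$ of

$$
\mu'=\mu+\langle u_d,\hat{\mathcal S}_{2d+1}u_d'\rangle .
$$

The estimator $\hat\lambda$ is the result of $d$ rounds, started at $\tilde\lambda$.

Let $\mathcal N_i$ now denote the noise of $\hat{\mathsf A}_i$. Replacing each $\hat{\mathcal S}_i$ by $\mathcal S(\mu)+\mathsf D^\top\mathcal N_i\mathsf D$ changes $\mu'$ by $\prec h^d$. This bound holds for the supremum over $\mu$, since the remainder in Lemma 5 is bounded in terms of the regularity constants only. We make this replacement. The noises belong to fresh blocks, so we may condition on the earlier rounds and treat $\mu$ as deterministic.

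*Step 3: three moment inequalities.* For a random vector $\zeta$ put

$$
[\zeta]=\|\mathbb E\zeta\zeta^\top\|_2^{1/2},\qquad[\zeta]_0=\Big(\sum_x(\mathbb E\zeta_x^2)^2\Big)^{1/4}\le[\zeta].
$$

The Hilbert–Schmidt norm is monotone on positive semidefinite matrices, so $[\zeta+\zeta']\le2([\zeta]+[\zeta'])$. For a deterministic matrix $V$ we have $[V\zeta]\le\|V\|[\zeta]$.

Let $\mathcal N$ be the noise of an estimator of type $h^2$, and write $x\sim y$ for indices within its band. For deterministic $\zeta$ and $\zeta'$,

$$
\mathbb E\langle\zeta',\mathcal N\zeta\rangle^2\prec h^2\sum_{x\sim y}\zeta_x'^2\zeta_y^2 .
$$

So for $\zeta$ independent of $\mathcal N$, the second moment matrix of $\mathcal N\zeta$ is dominated by the diagonal matrix with entries $\ell^Ch^2\sum_{y\sim x}\mathbb E\zeta_y^2$. For independent $\zeta,\zeta',\mathcal N$, the Cauchy–Schwarz inequality now gives

$$
[\mathcal N\zeta]\prec h[\zeta]_0,\qquad\|\langle\zeta',\mathcal N\zeta\rangle\|_{L^2}\prec h[\zeta]_0[\zeta']_0,\qquad\|\langle\zeta',V\zeta\rangle\|_{L^2}\le\|V\|[\zeta][\zeta'] .\tag{22}
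$$

*Step 4: the error.* Put $\delta_i=u_i-\bar v$ and $\Delta=|\mu-\lambda|\prec h$. Then $\delta_i\in\tilde w^\perp$ and $|\delta_0|\prec h$. Using $\mathsf R\tilde{\mathcal S}(\tilde\lambda)=\mathsf P$, we find

$$
\delta_i=\mathsf R\big(\tilde{\mathcal S}(\tilde\lambda)-\mathcal S(\mu)\big)\delta_{i-1}-\mathsf R\mathcal S(\mu)\bar v-\mathsf R\mathsf D^\top\mathcal N_i\mathsf Du_{i-1}.
$$

We have $\|\mathcal S(\mu)\bar v\|\le C\Delta$ and $[\mathsf Du_{i-1}]_0\le\Upsilon+[\mathsf D\delta_{i-1}]$. Hence (19) and (22) give

$$
[\mathsf D\delta_i]\prec h[\mathsf D\delta_{i-1}]+\Delta+h\Upsilon .
$$

After $d$ steps, (21) yields $[\mathsf D\delta_d]\prec\Delta+h\Upsilon$. The same holds for the independent copy $\delta_d'=u_d'-\bar v$. Now write

$$
\begin{aligned}
\mu'-\lambda={}&\big(\mu-\lambda+\langle\bar v,\mathcal S(\mu)\bar v\rangle\big)+\langle\delta_d+\delta_d',\mathcal S(\mu)\bar v\rangle\\
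&+\langle\delta_d,\mathcal S(\mu)\delta_d'\rangle+\langle\mathsf Du_d,\mathcal N_{2d+1}\mathsf Du_d'\rangle .
\end{aligned}
$$

By (20), (22) and Lemma 3, the $L^2$ norms of the four terms are, up to factors $\ell^C$, at most

$$
h\Delta,\qquad h\Delta,\qquad(\Delta+h\Upsilon)^2,\qquad h(\Upsilon+\Delta)^2 .
$$

Since $d\ge2$, (21) gives $h^d\le Ch\Upsilon^2$. Restoring the remainders and integrating over the earlier rounds, we get

$$
\|\mu'-\lambda\|_{L^2}\prec h\Upsilon^2+h\|\mu-\lambda\|_{L^2}.
$$

Projection onto $\mathcal M$ does not increase the error. After $d$ rounds, the mean squared error is therefore $\prec h^2\Upsilon^4\le Ch^{d+2}\|\nabla_he\|_{4,h}^4$. The estimator is bounded, so the event on which (17) fails contributes at most $Ch^{2d}\le Ch^{d+2}$. This proves the upper bound.

*Lower bound.* Consider a path of centred Gaussian laws with covariance matrices $\mathsf C_t$, $0\le t\le t_1$. Its Fisher information is

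$$
\mathcal F_t=\tfrac12\|\mathsf C_t^{-1/2}\dot{\mathsf C}_t\mathsf C_t^{-1/2}\|_2^2 .
$$

The Hellinger distance between its end points is at most $\int_0^{t_1}\mathcal F_t^{1/2}dt$. If this is a small constant, the two-point bound [26, Chapter 2] shows that every estimator of $\lambda_k$ has maximal root mean squared error at least $c|\lambda_k(t_1)-\lambda_k(0)|$.

The fraction in (12) lies between $\coth s-1/\sinh s$ and $\coth s+1/\sinh s$. Consequently,

$$
-\beta-1\le s\,\partial_s\log g_\omega(s)\le-\beta+1<0 .\tag{23}
$$

Along $(e^ta,\rho)$ the eigenfunctions are fixed and the eigenvalues are multiplied by $e^t$. So $\pm\dot{\mathsf C}_t\le(\beta+1)\mathsf C_t$ and $\mathcal F_t\le Cnm$. Take $t_1=c(nm)^{-1/2}$. ∎

#### 6.2.3 Proof of Corollary 1

Applying (8) to $e_k$ gives $\|\nabla_he_k\|_{p,h}\le C\|\nabla e_k\|_{L^p}$. Since $\|\cdot\|_{4,h}\le h^{d/4-d/p}\|\cdot\|_{p,h}$, the first assertion follows.

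For the second we use the following interior estimate. On a fixed ball $\mathcal B$, weak solutions of $-\operatorname{div}(a\nabla u)=f$ in $2\mathcal B$ satisfy

$$
\|\nabla u\|_{L^p(\mathcal B)}\le C_{p,K}\big(\|u\|_{L^\infty(2\mathcal B)}+\|f\|_{L^\infty(2\mathcal B)}\big).\tag{24}
$$

By Meyers [17], this holds for $p=4$ when $K$ is close enough to one. For $d=2$ it holds whenever $2\le p<2K/(K-1)$. This sharp range is due to Astala [3] and Leonetti and Nesi [15]. For $f\ne0$ it rests on the invertibility of Beltrami operators in the same range [4]. We apply (24) in the extended medium to $e_k$, which is bounded by (7).

For the third assertion, the De Giorgi–Nash theorem bounds $e_k$ in some space $C^{\gamma'}$. Hence $\|\nabla_he_k\|_{4,h}^4\le Ch^{2\gamma'-2}\|\nabla_he_k\|_{2,h}^2\le Ch^{2\gamma'-2}$, and any $\gamma<\gamma'$ will do. ∎

### 6.3 Proofs of Section 5

The upper bounds in Theorem 3 follow from Corollary 1 and (24), letting $p\uparrow2K/(K-1)$ when $K\ge2$. The bound $\mathfrak R_h(K)\ge ch^2$ follows from Theorem 2 at the medium $(I,1)$.

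It remains to prove the lower bound for $K>2$. We use nested radial stretchings, as in the extremal examples for quasiconformal maps [3].

*Step 1: the medium.* Fix $\max(\alpha,1/K)<\gamma<1$ and a small $\delta>0$. Put $\Lambda=\delta^{1/K-1}$, and define $\sigma$ by $\sigma^{\gamma-1}=\Lambda$. Then $\sigma/\delta\to0$ as $\delta\to0$. We require $\delta^{1/K}\le1/2$ and $3\sigma^\gamma\le\sigma^\alpha$. Constants may now depend on $\gamma$ and $\delta$.

Generation $0$ consists of one disc $D_0$ with centre $(1/4,1/2)$ and a small fixed radius $r_0$. Discs of generation $i$ have radius $r_i=r_0\sigma^i$. The *core* of such a disc is the concentric disc of radius $\delta r_i$. In each core we place at least $\delta^2/(2\sigma^2)$ disjoint discs of generation $i+1$, which is possible for small $\delta$. We stop at the generation $J$ with $10h\le r_J<10h/\sigma$. It contains $N_*\ge(\delta^2/2\sigma^2)^J$ discs.

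Let $\Phi_i$ be the identity outside the discs of generation $i$. On each of these discs, in coordinates centred at its midpoint, put

$$
\Phi_i(x)=\max(|x|/r_i,\delta)^{1/K-1}\,x .
$$

This map sends the disc onto itself. It is a dilation by $\Lambda$ on the core, and it has distortion $K$ on the remaining annulus.

Let $\Phi=\Phi_0\circ\dots\circ\Phi_{J-1}$. At almost every point, at most one factor is not conformal. So $a=a_\Phi$ has eigenvalues in $[1/K,K]$, and $\det\Phi'\ge1/K$. A disc of generation $i$ is mapped onto a disc of radius $\Lambda^ir_i=r_0\sigma^{\gamma i}$. On the discs of generation $J$ we have $a=I$ and $\Phi'=\Lambda^JI$.

In each disc of generation $J$, choose a grid cell within half the radius. On this cell place a fixed smooth nonnegative bump, rescaled so that it is supported within $h/4$ of the centre of the cell. Let $\phi$ be the sum of these $N_*$ bumps. For $0\le t\le h$, the media

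$$
a_t=e^{t\phi}a,\qquad\rho=1
$$

lie in $\Theta$. Dots denote derivatives in $t$, and spectral objects refer to $a_t$.

*Step 2: the eigenvalue moves.* At $t=0$, the function $U=e_1\circ\Phi^{-1}\ge0$ solves $-\Delta U=\lambda_1\varrho U$. Here $0<\varrho\le K$, and $\varrho=1$ outside $D_0$. By elliptic regularity and compactness, $U$ tends to $2\sin(\pi x_1)\sin(\pi x_2)$ in $C^1_{\rm loc}$ as $r_0\to0$, uniformly in the rest of the construction.

We may therefore fix $r_0$ so that $|\nabla U|\ge c$ on $D_0$. At $t=0$ this gives

$$
\dot\lambda_1=\int\phi\,a_t\nabla e_1\cdot\nabla e_1\ge cN_*h^2\Lambda^{2J}.\tag{25}
$$

By the uniform spectral gap, $\nabla e_1$ changes by at most $Ch$ in $L^2$ along the path. Since $N_*\Lambda^{2J}\to\infty$, (25) holds for all $t\le h$.

*Step 3: gradients of the eigenfunctions.* We claim that for $x\in\operatorname{supp}\phi$

$$
\sum_{s_k\le s}\tau|\nabla e_k(x)|^2\le Ch^{-2}\max(s^\beta,s^2).\tag{26}
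$$

By duality, it suffices to bound $\tau|\nabla u(x)|^2$ for a unit vector $u$ in the span of these $e_k$. Put $r=(\tau/s)^{1/2}$. We may assume $s\ge s_1$, so that $r\le C$. By (7), $\|u\|_{L^\infty}+r^2\|Lu\|_{L^\infty}\le C/r$.

Near $x$, the coefficient is smooth on the scale $h$. For $s\ge1$, the interior gradient estimate therefore gives $|\nabla u(x)|\le Cr^{-2}$, which is (26).

For $s<1$, let $D_0\supset\dots\supset D_J$ be the discs containing $x$, and put $\mathcal E_i^2=\int_{D_i}a\nabla u\cdot\nabla u$. Let $u'$ be the $a$-harmonic function on $D_i$ with the boundary values of $u$. Its energy norm is at most $\mathcal E_i$. Testing the equation with $u-u'$ bounds the energy norm of $u-u'$ by $Ch\mathcal E_i+Cr_i^2\|Lu\|_{L^\infty}$.

The function $u'\circ\Phi^{-1}$ is harmonic on the disc $\Phi(D_i)$. The disc $\Phi(D_{i+1})$ has relative radius $\sigma^\gamma$ and lies within half the radius of $\Phi(D_i)$. By the mean value inequality, the energy norm of $u'$ on $D_{i+1}$ is at most $2\sigma^\gamma\mathcal E_i$. For small $h$ we conclude that

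$$
\mathcal E_{i+1}\le\sigma^\alpha\mathcal E_i+Cr_i^2r^{-3}.
$$

Start from a generation with $r_i\asymp r$, where $\mathcal E_i\le C/r$ by Caccioppoli's inequality. Iteration gives $\mathcal E_J\le C(h/r)^\alpha/r$. The interior gradient estimate on $D_J$ now yields

$$
h|\nabla u(x)|\le C(\mathcal E_J+h^2r^{-3})\le Ch^{-1}s^{\beta/2},
$$

which proves (26).

*Step 4: the information.* We show that

$$
\mathcal F_t\le C\ell nN_* .\tag{27}
$$

With $\pi_k=\Pi e_k$, the covariance matrix of the normalized data is $\mathsf C=\sum_k\mathsf T_k\otimes\pi_k\pi_k^\top$. Here $\mathsf T_k=\frac12s_k^{-\beta}(e^{-s_k|i-j|})_{i,j\le n}$ is the Toeplitz matrix with symbol $g_\omega(s_k)$. Since $g_\omega(s)\ge ce^{-s}$, Lemma 1 gives $\mathsf C\ge cI$.

Split $g_\omega=g_\omega^{\rm lo}+g^{\rm hi}$, where

$$
g^{\rm hi}(s)=\frac1{2\Gamma(\beta)}\int_0^1r^{\beta-1}e^{-rs}\,dr ,
$$

and split $\mathsf C$ accordingly. The domain of $L$ does not depend on $t$, and

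$$
\dot Lu=-\operatorname{div}(\phi a_t\nabla u)=\phi Lu-a_t\nabla\phi\cdot\nabla u .\tag{28}
$$

Duhamel's formula gives

$$
\dot p_r(x,y)=-\int_0^r\!\!\int\phi\,a_t\nabla p_{r'}(x,\cdot)\cdot\nabla p_{r-r'}(y,\cdot)\,dr' .\tag{29}
$$

First consider $\mathsf C^{\rm hi}$. It is the identity in time, tensored with an integral of the matrices $h^2p_r(x,y)$ over $r\le\tau$ against a measure of bounded mass. The support of $\phi$ has distance at least $ch$ from all sensors. So (6) and the interior parabolic gradient estimate give

$$
|\nabla_zp_r(x,z)|\le Ch^{-3}e^{-c|x-z|^2/h^2}\qquad(x\in\mathbb G,\ z\in\operatorname{supp}\phi,\ r\le\tau).
$$

By (29), $h^2|\dot p_r(x,y)|\le C\sum_ze^{-c(|x-z|^2+|y-z|^2)/h^2}$, where $z$ runs over the centres of the bumps. Hence $\|\dot{\mathsf C}^{\rm hi}\|_2^2\le CnN_*$.

The matrix $\mathsf C^{\rm lo}$ involves only heat kernels at times $r\ge\tau$. Put $V_{kl}=\tau\langle e_k,\dot Le_l\rangle$. Expanding (29) in eigenfunctions gives

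$$
\dot{\mathsf C}^{\rm lo}=\sum_{k,l}V_{kl}\,\mathsf T_{kl}\otimes\pi_k\pi_l^\top ,
$$

where the symbol of the Toeplitz matrix $\mathsf T_{kl}$ is the divided difference of $g_\omega^{\rm lo}$ at $s_k,s_l$.

For $s\le1$, we have $g_\omega\ge c$, while $g^{\rm hi}$ and its derivative are bounded. For $s\ge1$, we have $g_\omega\asymp s^{-\beta}$, while $g_\omega^{\rm lo}$ and its derivative are $O(e^{-s})$. Together with (23), this gives

$$
|g_\omega^{\rm lo}(s)|+s|\partial_sg_\omega^{\rm lo}(s)|\le Ce^{-s/2}g_\omega(s).
$$

Let $s_k\le s_l$. Since $g_\omega$ is decreasing, distinguishing $s_l\le2s_k$ from $s_l>2s_k$ yields $\pm\mathsf T_{kl}\le Ce^{-s_k/2}s_l^{-1}\mathsf T_k$. With $q_k=e^{-s_k}\ge q_l$, the tridiagonal form of $\mathsf T_l^{-1}$ gives

$$
\operatorname{tr}(\mathsf T_k\mathsf T_l^{-1})=\Big(\frac{s_l}{s_k}\Big)^\beta\Big(1+(n-1)\frac{1-2q_kq_l+q_l^2}{1-q_l^2}\Big)\le n\Big(\frac{s_l}{s_k}\Big)^\beta .
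$$

The map $(y_k)_k\mapsto\mathsf C^{-1/2}\sum_k\mathsf T_k^{1/2}y_k\otimes\pi_k$ has norm one, because its product with its adjoint is the identity. Therefore

$$
\|\mathsf C^{-1/2}\dot{\mathsf C}^{\rm lo}\mathsf C^{-1/2}\|_2^2\le\sum_{k,l}V_{kl}^2\,\|\mathsf T_k^{-1/2}\mathsf T_{kl}\mathsf T_l^{-1/2}\|_2^2\le Cn\sum_ke^{-s_k}s_k^{-\beta}\sum_lV_{kl}^2s_l^{\beta-2}.
$$

Since $1<\beta<2$, we have $s^{\beta-2}\le s^{-1}+1$. Apply Bessel's inequality to the first form of (28) in the energy scalar product, and Parseval's identity to the second form. This gives

$$
\sum_lV_{kl}^2(s_l^{-1}+1)\le C\int_{\operatorname{supp}\phi}\big(\tau|\nabla e_k|^2+s_k^2e_k^2\big).
$$

Now sum over $k$ dyadically, using (7) and (26). There are $O(\ell)$ dyadic scales below one, so the total is at most $Cn\ell h^{-2}|\operatorname{supp}\phi|\le C\ell nN_*$. This proves (27).

*Step 5: conclusion.* Apply the two-point bound of Section 6.2.2 with $t_1=ch(\ell N_*)^{-1/2}$. By (25), (27) and $\sigma^J\asymp h$,

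$$
\mathfrak R_h(K)\ge c\ell^{-1/2}h^3N_*^{1/2}\Lambda^{2J}\ge c\ell^{-1/2}h^2\,2^{-J/2}(\delta\Lambda^2)^J .
$$

Here $\delta\Lambda^2=\delta^{2/K-1}=\sigma^{-(1-\gamma)(K-2)/(K-1)}$. For any $\varepsilon>0$, we have $2^{-J/2}\ge ch^\varepsilon$ once $\delta$ is small enough. Hence

$$
\mathfrak R_h(K)\ge c\,h^{\,2-\frac{K-2}{K-1}(1-\gamma)+2\varepsilon}.
$$

Letting $\varepsilon\downarrow0$ and $\gamma\downarrow\max(\alpha,1/K)$ completes the proof of Theorem 3. ∎
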